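\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\bE}{\overline E}
\newcommand{\bF}{\overline F}
\newcommand{\bT}{\overline\Theta}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}

\begin{abstract}
Let $G=SL_n$ over an algebraically closed field of characteristic $p$, so that the Coxeter number is $h=n$. The main result shows that, if $p$ is sufficiently large and $n\geq p-p^{1/25}$, then some Weyl module for $G$ has no $\Delta^p$-filtration, and Donkin's tilting module conjecture is false for $G$. Thus Jantzen's 1980 question has a negative answer, and Donkin's conjecture fails, for primes which exceed $h$ by an arbitrarily large amount. The proof realizes a prescribed submodule of a tilting module by applying translation functors to a restricted irreducible module. It is also shown, for every simple, simply connected group and every prime, that a positive answer to Jantzen's question implies Donkin's conjecture.
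\end{abstract}

\title[Weyl modules without $p$-filtrations]{Weyl modules without $p$-filtrations above the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$, and let $h$ be its Coxeter number. A $\Delta^p$-filtration of a $G$-module is a filtration with sections $L(\mu_0)\otimes\Delta(\mu_1)^{[1]}$, where $\mu_0$ is restricted and $\mu_1$ is dominant. In 1980, Jantzen \cite{J2} asked whether every Weyl module has one. Ten years later, Donkin \cite{D} conjectured that the injective indecomposable modules for the Frobenius kernel $G_1$ are restrictions of indecomposable tilting modules.

Both statements hold for large primes. Parshall and Scott \cite{PS} constructed $\Delta^p$-filtrations for $p\geq 2h-2$, assuming the Lusztig character formula, and Andersen \cite{A} did so unconditionally for $p\geq h(h-2)$. Donkin's conjecture is known for $p\geq 2h-4$ \cite{BNPS3}. Bendel, Nakano, Pillen and Sobaje found counterexamples to both statements \cite{BNPS0,BNPS2}, all with $p<h$ and none in type $A$. They ask in \cite[\S2.3]{BNPS3} whether Jantzen's question has a positive answer for $p>h$. In \cite[\S4]{BNPS4}, they conjecture that Donkin's conjecture holds for $p\geq h$, and for all $p$ in type $A$.

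Theorem \ref{main}, the main result below, answers this question negatively and disproves both conjectures. For every sufficiently large prime $p$, both statements fail for $SL_n$ as soon as $n\geq p-p^{1/25}$. In particular, no hypothesis of the form $p\geq h+C$ is sufficient for either.\footnote{No attempt has been made to optimize the exponent, or to make ``sufficiently large'' explicit. The method proceeds through Donkin's conjecture, so it does not decide Jantzen's question in the range $2h-2\leq p<h(h-2)$.}

Theorem \ref{JD} shows first that a positive answer to Jantzen's question implies Donkin's conjecture. This was known if $\mathrm{St}\otimes L(\lambda)$ is assumed to be tilting for restricted $\lambda$ \cite{S}, \cite[Thm.~4.4.1]{BNPS1}, or if the Humphreys--Verma conjecture is assumed \cite[\S4.3]{BNPS4}. The proof here adds an induction on good filtration dimension to the argument of the first two references.

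Donkin's conjecture forces the multiplicity modules (see item (2) below) of many modules built from a restricted irreducible module to be tilting. In \S4, we construct a quotient $\overline X$ of a tilting module $X$ for which this property fails. The reason is that Pl\"ucker relations hold in a multiplicity module of $\overline X$. In \S5, we build $\overline X$ from a restricted irreducible module $L(\xi)$ for the same group. This step uses an identity between Euler classes which is special to characteristic $p$. It is proved in the Appendix. The auxiliary rows of $\xi$ lie between its extreme rows, and this is what keeps $n$ below $p$.

The idea of making Euler classes carry out arithmetic modulo a large prime in a group of small rank is due to Williamson \cite{W}. The padding in \S5 is modeled on the construction of Lanini and McNamara \cite{LM}, which moves a singularity of a Schubert variety into a single cell. The calculation of contravariant forms follows Jantzen \cite{J1}.

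\medskip
\begin{center}{\bf Notation}\end{center}
\medskip

Unexplained notation and standard results are as in \cite{J3}. Modules are finite dimensional.
\begin{enumerate}
\item $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$, $T(\lambda)$: the irreducible, Weyl, induced and indecomposable tilting modules. ``Self-dual'' refers to contravariant duality.
\item For $c$ restricted, $\hat c=2(p-1)\rho+w_0c$ and $Q(c)=T(\hat c)$. {\it Donkin's conjecture} states that $Q(c)|_{G_1}$ is always the injective hull of $L(c)$. The {\it multiplicity modules} of $M$ are the $G$-modules $\sM_c(M)=\Hom_{G_1}(Q(c),M)^{[-1]}$. For $GL_N$, they are formed after restriction to $SL_N$.
\item For $GL_N$: $V$ is the natural module, with basis $u_i$ of weights $\epsilon_i$ and dual basis $u_i^*$. Also, $\omega_j=\epsilon_1+\dots+\epsilon_j$ and $\theta=\epsilon_1-\epsilon_N$. Products are taken in the commutative ring $\bigoplus_\mu\nabla(\mu)$, in which $\sum u_iu_i^*=0$.
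\item If $M$ has highest weight $\mu$, its {\it truncation} to an interval of rows is the sum of the weight spaces whose weights agree with $\mu$ outside that interval. It is a module for the corresponding Levi subgroup.
\item $\Res(A,B)$ is the resultant of two monic polynomials in $t$.
\end{enumerate}

\section{Jantzen's question and Donkin's conjecture}

In this section, $G$ is simple and simply connected. For a $G_1$-projective $G$-module, the integral of $G_1$ gives a $G$-isomorphism from the coinvariants to the invariants. Hence, if $P$ is $G_1$-projective, there is a natural $G$-isomorphism
\begin{equation}\label{dual}
\Hom_{G_1}(P,M)^*\cong\Hom_{G_1}(M,P).
\end{equation}

\begin{thm}\label{JD}
If every Weyl module for $G$ has a $\Delta^p$-filtration, then Donkin's conjecture holds for $G$.
\end{thm}

\begin{proof}
We show that $T=Q(b)$ is $G_1$-indecomposable by induction on $(\hat b,\rho^\vee)$. The module $T$ is $G_1$-injective. Put $S_c=\Hom_{G_1}(L(c),T)^{[-1]}$ for $c$ restricted. If $\nu$ is a dominant weight of $S_c$, then $\hat c+p\nu\leq\hat b$. Thus $S_b=k$, and the inductive hypothesis applies to each $c\neq b$ with $S_c\neq0$.

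For such a $c$, the bottom section of a $\Delta^p$-filtration of $Q(c)$ lies in the $G_1$-socle $L(c)$. Hence $Q(c)/L(c)$ has a $\Delta^p$-filtration. Consider the exact sequence
\begin{equation}\label{seq}
0\to\Hom_{G_1}(Q(c)/L(c),T)^{[-1]}\to\sM_c(T)\to S_c\to0.
\end{equation}
The middle term has a good filtration. Indeed, $Q(c)\otimes\Delta(\nu)^{[1]}$ has a Weyl filtration, so
$$\Ext^1_G(\Delta(\nu),\sM_c(T))=\Ext^1_G(Q(c)\otimes\Delta(\nu)^{[1]},T)=0.$$
The left hand term is filtered by modules $S_{c'}\otimes\nabla(\mu)$. If $d$ is the largest good filtration dimension of any $S_{c'}$, then (\ref{seq}) gives $d\leq\max(d-1,0)$. So $d=0$.

Each $S_c$ is self-dual by (\ref{dual}), hence tilting. Therefore (\ref{seq}) splits. A splitting gives a $G$-map $Q(c)\otimes S_c^{[1]}\to T$ which is bijective on the $L(c)$-isotypic parts of the $G_1$-socles. It is thus a split injection over $G_1$. Its contravariant dual is a split surjection over $G_1$, so is also bijective on these parts, by dimensions. The composite of the two maps is then an isomorphism. Since $T$ is indecomposable and $c\neq b$, this is impossible.
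\end{proof}

\begin{prop}\label{split}
Assume Donkin's conjecture for $G$. Let $a,c$ be restricted, and let $\Theta$ be a direct summand of a functor $T\otimes-$ with $T$ tilting. Then the maps
$$\sM_c(\Theta L(a))\to\sM_c(\Theta Q(a)),\qquad \sM_c(\Theta Q(a))\to\sM_c(\Theta L(a))$$
are, respectively, a split injection and a split surjection of tilting modules.
\end{prop}

\begin{proof}
We can assume that $\Theta=T\otimes-$. By \cite[II.E.8--9]{J3}, $T^*\otimes Q(c)$ is a direct sum of modules $Q(b)\otimes T(\nu)^{[1]}$. This reduces the claim to the case $T=k$, $c=a$. The identity of $Q(a)$ splits the surjections from $\End_{G_1}Q(a)$ onto $\Hom_{G_1}(Q(a),L(a))$ and onto $\Hom_{G_1}(L(a),Q(a))$. The latter is dual to the injection in question, by (\ref{dual}).
\end{proof}

\section{A summary of known results on translation functors}

From now on, $G=GL_N$ with $N<p$. Represent a dominant weight $\mu$ by beads at the positions $b_i=\mu_i+N-i$. The position $pj+r$, with $0\leq r<p$, has {\it height} $j$ and lies on {\it runner} $r$. Runners are numbered from left to right, and the beads on one runner form a {\it pile}. A step between positions $pj+r$ and $pj+r+1$ has {\it color} $r$.

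Let $F_r^{(a)}$ be the summand of $\Lambda^aV\otimes-$, defined by central characters, which transfers $a$ beads from runner $r$ to runner $r+1$. Let $E_r^{(a)}$ be its adjoint. These functors are defined over ${\mathbb Z}_p$, and they commute with tensoring by Frobenius twists. The module $F_r^{(a)}\Delta(\mu)$ has a Weyl filtration with one section for each way of moving $a$ beads one step of color $r$ into vacant positions. The {\it dot} $x$ on $F_r=F_r^{(1)}$ or $E_r$ is the nilpotent part of $\Omega=\sum e_{ij}\otimes e_{ji}$. We use the following facts; see \cite{BK}, \cite[\S\S5, 7.5]{CR}, \cite{R} and \cite{KK}.

\smallskip
(T1) List by height the beads of $\mu$ which can make a step of color $r$, in either direction. Repeatedly cancel a bead on runner $r+1$ against a bead on runner $r$ which is next below it in the list. Suppose that $\varphi$ beads on runner $r$ remain. Then $F_r^{(\varphi)}L(\mu)$ is the irreducible module obtained by moving them, and $\End F_rL(\mu)=k[x]/(x^\varphi)$. If $\varphi>0$, then $F_rL(\mu)$ has irreducible socle. The same holds for $E_r$ and the beads remaining on runner $r+1$.

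\smallskip
(T2) If runner $r$ has $d\geq0$ more beads than runner $r+1$, then $E_rF_rM\cong F_rE_rM\oplus M^{\oplus d}$. The copies of $M$ are embedded by $x^j\eta$, $0\leq j<d$, where $\eta$ is the unit. The two dots agree on the image of $\eta$, up to sign. For $r\neq r'$, interchanging $V$ and $V^*$ gives an isomorphism $E_rF_{r'}\cong F_{r'}E_r$ which respects dots.

\smallskip
(T3) Fix an interval of runners, and consider only the functors $E_r,F_r$ within it. Let $L^0$ be irreducible and killed by the $F_r$, and write $\End E_rL^0=k[x]/(x^{d_r})$. The sums of summands of the modules $E_{r_1}\cdots E_{r_j}L^0$ form a minimal categorification $\sV$. It is stable under the $F_r$, and its morphisms are given by cyclotomic quiver Hecke algebras. Consequently, if $L$ is a module for any general linear group and $x^{d_r}E_rL=0$ for all $r$, there is a functor $\sF$ on $\sV$, unique up to isomorphism, which sends $L^0$ to $L$ and commutes with the $E_r$ and the quiver Hecke action. If $L$ is also killed by the $F_r$, and has the same differences of adjacent pile sizes as $L^0$, then $\sF$ commutes with the $F_r$ and their dots as well.

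\smallskip
(T4) The coefficients of $\prod(t-b_i)$ define elements of the Harish-Chandra center. On a block, this polynomial factors as $\prod_rP_r(t-r)$, where $P_r$ is monic with nilpotent lower coefficients. Call $P_r$ the polynomial of the pile on runner $r$. The functor $F_r^{(a)}$ transfers a factor from $P_r$ to $P_{r+1}$, and the roots of this factor are the $a$ dots.

\smallskip
(T5) Moving a pile to an adjacent empty runner is an equivalence. Moving part of it there is a {\it split}, and moving all of it onto another pile is a {\it merge}. Up to these equivalences, splits and merges do not depend on the runners used, merging is associative, and $F_r^{(a)}$ and $E_r^{(a)}$ consist of a split followed by a merge. A split followed by the reverse merge is extension of scalars from the center to the universal factorization $P_r=P'P''$. Thus a sequence of splits and merges which begins and ends with a single pile of size $m$ sends a module $M$ with scalar central action to $H\otimes M$, where $H$ is obtained from $k$ and $t^m$ by the corresponding universal factorizations.

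\smallskip
Suppose that the center acts on $M$ by scalars, and that $\Theta=F_r^{(a)}$ or $E_r^{(a)}$. Let $\bT M$ be the largest quotient of $\Theta M$ on which the center acts by scalars. By (T4), it is the quotient by the symmetric polynomials of positive degree in the dots. This construction commutes with truncation.

\section{A multiplicity module which is not tilting}

Call $\mu$ {\it nested} if the heights occupied on each runner form an interval, and these intervals are totally ordered by inclusion.

\begin{lem}\label{nested}
If $\mu$ is nested, then $L(\mu)=\nabla(\mu)=T(\mu)$.
\end{lem}

\begin{proof}
Let $\mu'\leq\mu$ be dominant with the same pile sizes. Its beads lie at heights in the longest interval of $\mu$, so the corresponding pile is unchanged. Deleting that pile preserves dominance. Hence $\mu'=\mu$ by induction, and the linkage principle applies.
\end{proof}

By Pieri's rule, the sections of a good filtration of $S^aV\otimes\nabla(\mu)$ are obtained by moving beads forward a total of $a$ steps, no bead reaching the original position of another. For $S^aV^*$, the beads move backward. These modules are tilting if $a<p$ and $\mu$ is nested.

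Let $s\geq1$, and let $\ell=0$ or $\ell\geq2$. A nested weight $\lambda$ has {\it shape} $(\ell,s)$ if runners $0,1,2$ are occupied at the heights
$$[2,\ell],\qquad[0,\ell+s],\qquad[1,\ell],$$
respectively, and all other beads have heights in $[2,\ell]$. Shape $(0,s)$ is a Steinberg weight. Write $\mu^\up=\mu+(p-1)\epsilon_N$ and $\mu^\dn=\mu-(p-1)\epsilon_1$. Then $\lambda^\up$ is nested, and so are $\lambda^\dn$ and $\lambda^{\up\dn}$ when $s=2$.

Put $L=L(\lambda)$ and $P=\bE_0L$. Let $Y$ be the cokernel of the counit $\varepsilon:F_1E_1P\to P$. If $\ell=0$, then $Y=P$.

\begin{lem}\label{koszul}
There is a $G$-map $\pi:S^pV^*\otimes L(\lambda^\up)\to Y$ which sends $yf\otimes z$ to the class of $y\otimes fz$, for $y\in V^*$ and $f\in S^{p-1}V^*$. In particular, the highest weight vector of $Y$ generates the irreducible module $L(\lambda^\up)\otimes V^{*[1]}$.
\end{lem}

\begin{proof}
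In the summand of $S^{p-2}V^*\otimes L(\lambda^\up)$ which uses the colors $2,\dots,p-1$, only the lowest bead can make the step of color $2$. So this summand is $Z=\nabla(\lambda+\epsilon_N)$, which is therefore irreducible. Since $E_1Z=L$, it is a quotient of $F_1L$.

It suffices to show that the map
$$V^*\otimes V^*\otimes Z\to E_0L,\qquad y\otimes y'\otimes z\mapsto y\otimes y'z-y'\otimes yz,$$
becomes zero in $Y$. It is not surjective, since it becomes zero in $\nabla(\lambda-\epsilon_N)$. The relevant block of its source is a quotient of $E_0E_1F_1L\oplus E_1E_0F_1L$. By (T2), this is the sum of $F_1E_1E_0L$ and copies of $E_0L$. The first maps into the image of the counit, by adjunction. The others map into $xE_0L$, by (T1).

Finally, $E_1\nabla(\lambda-\epsilon_N)=0$, so $Y$ maps onto $\nabla(\lambda-\epsilon_N)$. Hence $\pi$ is nonzero on the highest weight vector.
\end{proof}

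\begin{lem}\label{contraction}
Let $s=2$.

{\rm(a)} For $\mu=\lambda$ or $\lambda^\up$, the rule $z\otimes u^{[1]}\mapsto u\otimes u^{p-1}z$ embeds $L(\mu^\dn)\otimes V^{[1]}$ in $\bF_1L(\mu)$.

{\rm(b)} Let $Y'$ be any quotient of $P$ for which the map $\pi$ exists. The composite
$$L(\lambda^{\up\dn})\otimes(V\otimes V^*)^{[1]}\to\bF_1L(\lambda^\up)\otimes V^{*[1]}\to\bF_1Y'$$
vanishes on $L(\lambda^{\up\dn})\otimes(\sum u_i\otimes u_i^*)^{[1]}$.
\end{lem}

\begin{proof}
Write $\partial_i=\partial/\partial u_i$. We first prove that
\begin{equation}\label{exact}
\textstyle\sum_iu_i\otimes(\partial_ig)z=0\quad\text{in }\bF_1L(\mu),\qquad g\in S^pV,\ z\in L(\mu^\dn).
\end{equation}
Taking $g=uf$, the left hand side defines a $G$-map $V\otimes S^{p-1}V\otimes L(\mu^\dn)\to F_1L(\mu)$. The relevant block of the source is $\bigoplus_rF_rZ_r$, where $Z_r$ is the summand of $S^{p-1}V\otimes L(\mu^\dn)$ using every color except $r$. Only the top bead can make a step of color $0$, and it must first use the colors $2,\dots,p-1$. Thus $Z_1=L(\mu)$, and $Z_r=0$ for $r\neq0,1$. In $Z_0$, the step of color $1$ can only be made by a bead of height $0$, and $F_0$ can then only move the top bead. So $F_0Z_0$ is zero or the irreducible module $\nabla(\lambda+\epsilon_N)$. Its image lies in the socle of $F_1L(\mu)$, hence in $xF_1L(\mu)\neq0$. On $F_1Z_1$, the map kills the highest weight vector, because $\partial_1u_1^p=0$. By (T1), its image also lies in $xF_1L(\mu)$. This proves (\ref{exact}).

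Applying (\ref{exact}) to $g=((u+u')^p-u^p-u'^p)/p$ shows that the rule in (a) is additive in $u$. This gives (a).

For (b), put $\kappa=\sum u_iu_i^*$, and write $\kappa^p=\sum u_i^pu_i^{*p}+pW$ as integral polynomials. Then
$$u_i^{p-1}u_i^{*p}=u_i^*\kappa^{p-1}-\partial_iW.$$
The image of $z\otimes(\sum u_i\otimes u_i^*)^{[1]}$ is $\sum u_i\otimes\pi(u_i^{*p}\otimes u_i^{p-1}z)$. The term $u_i^*\kappa^{p-1}$ contributes the class of $\sum u_i\otimes u_i^*\otimes\kappa^{p-1}z$, which is zero. Each monomial of $W$ can be written $gyf$, with $g\in S^pV$, $y\in V^*$, $f\in S^{p-1}V^*$. It contributes the class of $\sum u_i\otimes y\otimes(\partial_ig)fz$. Since $fz\in L(\lambda^\dn)$, this vanishes by (\ref{exact}) and the isomorphism $F_1E_0\cong E_0F_1$.
\end{proof}

\begin{lem}\label{factor}
The natural map $Y\to\nabla(\lambda-\epsilon_N)$ factors through $\bE_1\bF_1P$.
\end{lem}

\begin{proof}
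The difference of the two dots on $E_1E_0L$ factors through $E_0E_1L=0$. Hence $x=0$ on $E_1P$. Let $\sigma:F_1E_1\to E_1F_1$ be induced by interchanging $V$ and $V^*$. Since $-\Omega$ acts on $V^*\otimes V$ as evaluation followed by coevaluation, $\eta\varepsilon=\sigma x-x\sigma$, where $x$ is the dot on $E_1$. Therefore $\eta$ induces a map $Y\to\bE_1\bF_1P$. On the other hand, $E_1$ kills $\nabla=\nabla(\lambda-\epsilon_N)$, so (T2) shows that $\eta$ induces an isomorphism $\nabla\to\bE_1\bF_1\nabla$.
\end{proof}

Now let $w\geq2$, and let $\lambda$ have shape $(\ell,w+1)$ with $\ell\geq2$. Put $\Theta_j=F^{(j)}_{w+1-j}$ for $1\leq j\leq w$, and define
\begin{equation}\label{X}
X=\Theta_1\cdots\Theta_wE_1F_1E_0L(\lambda),\qquad
\overline X=\bT_1\cdots\bT_w\bE_1\bF_1\bE_0L(\lambda).
\end{equation}

\begin{thm}\label{nontilting}
Suppose that $N+w=p+1$ and $w(w+1)/2<p$. Assume Donkin's conjecture for $SL_N$. Then some multiplicity module of $\overline X$ is not tilting.
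\end{thm}

\begin{proof}
Define restricted weights by $c_{w+1}=\lambda^\up$ and $c_j+p\omega_j=c_{j+1}+\omega_j$, and put $c=c_1$. The first $j+1$ beads of $c_{j+1}$ lie at consecutive heights on runner $w+1-j$. For $j\leq w$, put $\Lambda_j=\Lambda^jV$ and $M_j=\bT_jL(c_{j+1})$. Put $\Lambda_{w+1}=V^*$ and $M_{w+1}=Y$. Let $D_j\subseteq M_j$ be generated by the highest weight vector. Its head is $L(c_j)\otimes\Lambda_j^{[1]}$.

Since $\Lambda_j$ is minuscule, $\sM_{c_j}(M_j)=\Lambda_j$. For $j\leq w$, this is also $\sM_{c_j}(\Theta_jL(c_{j+1}))$. By Proposition \ref{split}, the evaluation map $Q(c_j)\otimes\Lambda_j^{[1]}\to D_j$ then lifts to a map $Q(c_j)\otimes\Lambda_j^{[1]}\to\Theta_jQ(c_{j+1})$. Composing the first $j-1$ lifts with the $j$th evaluation map gives
$$\phi_j:\Lambda_1\otimes\cdots\otimes\Lambda_j\to\sM_c(\bT_1\cdots\bT_{j-1}D_j)\to\sM_c(\bT_1\cdots\bT_{j-1}M_j).$$
When $D_j$ is replaced by its head, the first arrow becomes $\phi_{j-1}\otimes1$. So $\phi_j$ is nonzero on the highest weight $\nu_j$ of its source. Let $\sK_j$ be the kernel of the surjection from that source onto $\nabla(\nu_j)$.

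We claim that {\it $\phi_j$ kills every vector in $\sK_j$ of weight $\geq\nu_j-\theta$.} This is trivial for $j=1$. By the presentation of Schur modules \cite{ABW},
$$\sK_j=\sK_{j-1}\otimes\Lambda_j+\Lambda_1\otimes\cdots\otimes\Lambda_{j-2}\otimes J,$$
where $J$ is the kernel of the Cartan product on $\Lambda_{j-1}\otimes\Lambda_j$.

\medskip\noindent\underline{The first summand.}
If $j=w+1$, then $D_j$ is irreducible by Lemma \ref{koszul}, and induction applies directly. Let $j\leq w$. The source of $\phi_j$ is polynomial of degree $<p$, so is completely reducible. It is therefore enough to consider a maximal vector, of weight $\mu\geq\nu_j-\theta$. The partition $\mu$ has at most $j+1$ parts. By Lemma \ref{koszul} for shape $(0,j)$, twisted by a power of the determinant, the truncation of $D_j$ to the first $j+1$ rows is irreducible. Hence replacing $D_j$ by its head does not change the $\mu$-weight space of $\sM_c(\bT_1\cdots\bT_{j-1}D_j)$. Induction applies again.

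\medskip\noindent\underline{The second summand.}
The module $J$ is completely reducible, and only one constituent $J'$ contributes to the weights in question. It is $L(\omega_{j-2}+\omega_{j+1})$ if $j\leq w$, and $\Lambda^{w-1}V$ if $j=w+1$. We show that
$$Q(c_{j-1})\otimes J'^{[1]}\to\bT_{j-1}M_j$$
is zero. The source is generated by $z\otimes v$, where $z$ is a weight vector lifting the highest weight vector of $L(c_{j-1})$, and $v$ is the highest weight vector of $J'$.

Truncate to the rows $j-1,j,j+1$ if $j\leq w$, and to the rows $w,\dots,N$ if $j=w+1$. Up to a power of the determinant, we are in the situation of Lemma \ref{contraction}, for shape $(0,2)$ or $(\ell,2)$, with $Y'$ the truncation of $M_j$. The truncations of $D_j$ and $D_{j-1}$ are the irreducible modules of Lemmas \ref{koszul} and \ref{contraction}(a), and $v$ becomes $\sum u_i\otimes u_i^*$. Thus $z\otimes v$ maps to zero by Lemma \ref{contraction}(b). This proves the claim.

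\medskip
Put $\nu=\nu_{w+1}=(w,w-1,\dots,1,0,\dots,0,-1)$. Then $(\nu+\rho,\theta^\vee)=N+w=p+1$. So $\nu-\theta$ lies in the bottom alcove, $\nu$ is its reflection in the upper wall, and $\Delta(\nu)$ has radical $L(\nu-\theta)$. This radical lies in $\sK_{w+1}$. Now $\phi_{w+1}$ and Lemma \ref{factor} give maps
$$\Delta(\nu)\to\sM_c(\overline X)\to\sM_c(\nabla(c+p\nu))\to\nabla(\nu)$$
with nonzero composite. By the claim, the first map is not injective. If $\sM_c(\overline X)$ were tilting, these maps would extend and lift to maps $T(\nu)\to\sM_c(\overline X)\to T(\nu)$. Their composite would be nonzero on the highest weight, hence invertible. This is a contradiction.
\end{proof}

\section{Realization by a restricted irreducible module}

The purpose of this section is to prove the following result.

\begin{thm}\label{realize}
There is a constant $C$ with the following property. Suppose that $w\geq2$ and $Cw^{24}\log^4p\leq N<p$. Then there is a weight $\lambda$ of shape $(\ell,w+1)$, for some $\ell\geq2$, such that, if Donkin's conjecture holds for $SL_N$, every multiplicity module of $\overline X$ is tilting.
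\end{thm}

Put $q=w+3$ and $n_0=w+4$. Let $\Xi$ denote the sequence of $q$ functors in (\ref{X}), performed by splits and merges on two piles $B$ and $B'$ of sizes $w+3$ and $1$. These piles play the parts of runners $1$ and $2$, and the other runners involved are empty. Let $U_1$ be the polynomial of the right hand piece of $B$ after the first functor. For $i>1$, let $U_i$ be the polynomial of the rightmost pile after the $i$th functor. When $\Xi$ is applied to a module with scalar central action, each $U_i$ divides $t^{n_0}$. Let $R_0$ be the graded algebra which is universal for $q$ such divisors. By (T4), tensoring with $k$ over $R_0$ has the effect of putting a bar over each functor.

The number $n=\sum\deg U_i$ satisfies $n_0\leq n=O(w^2)$, and $R_0$ vanishes in degrees above $n^2$. Fix a program for $U_1,\dots,U_q$ as in Theorem \ref{program}. Let $m$ be its size, and let $a$ be the number of its moves of type (Z).

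\medskip
\begin{center}{\bf The weight $\xi$ and the functor $\Theta$}\end{center}
\medskip

Divide the heights into consecutive intervals, called {\it bands}. The lowest is the {\it main band} $[0,w+2]$. Above it, in increasing order, come the {\it auxiliary bands}
\begin{equation}\label{order}
C_q,\dots,C_1,\quad C'_q,\dots,C'_1,\quad K,\quad Z_a,\dots,Z_1.
\end{equation}
Each $C_i$ and $C_i'$ has length $n_0$, the band $K$ has length $m$, and each $Z_j$ has length $1$. The remaining heights form one more band. Let $\ell$ be at least the height of $Z_1$. From left to right, the abacus of $\xi$ has three parts.

\begin{enumerate}
\item {\it The frame.} Runners $0,\dots,w$ are occupied at heights $[2,\ell]$, and runner $w+1$ at heights $[w+3,\ell+w+1]$.
\item {\it The window.} It contains a pile $B$ at heights $[0,w+2]$, a single bead $B'$ at height $1$, and one pile filling each auxiliary band. These are arranged in the order
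$$B,\ C_1,C_1',\ B',\ C_2,C_2',\dots,C_q,C_q',\ K,\ Z_1,\dots,Z_a,$$
and are followed by a supply of empty runners.
\item {\it The padding.} For each auxiliary band, there is a runner occupied from height $2$ to just below that band. These runners are adjacent, in the order (\ref{order}). One further runner is occupied at heights $[2,j+1]$, where $0\leq j<w+2$.
\end{enumerate}
Consecutive beads are at distance at most $p$, so $\xi$ is restricted.

We now describe a product $\Theta$ of functors $F_r^{(b)}$ within the window. Each is accompanied by a {\it standard} motion, in which the beads moved come from the highest band present on runner $r$. Piles are slid to the right as needed, so that each split uses at most one new runner. Two adjacent piles from different bands can be merged and then split, with the higher band ending on the right. If the higher band began on the left, we say that it {\it passes} the other. If it began on the right, we say that the piles {\it touch}. Bands with several piles pass pile by pile, and touch through their nearest piles.

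\begin{enumerate}
\item[(i)] Split each $C_i$ and each $C_i'$ into two piles, the right hand one of size $\deg U_i$. Let $C_i$ touch $C_i'$.
\item[(ii)] For $i=q-1,\dots,1$, let $C_i'$ pass $B'$ (if $i=1$) and $C_{i+1},\dots,C_q$.
\item[(iii)] For $i=1,\dots,q$, perform the $i$th functor of $\Xi$. Then let the pile with polynomial $U_i$ touch $C_i$, and let $C_i$ pass $B'$ (if $i=1$) and $C_{i+1},\dots,C_q$.
\item[(iv)] Run the program on $K$, listing its piles from right to left. Moves (M) and (S) are merges and splits. For the $j$th move (Z), let $K$ touch $Z_j$, and let $Z_j$ pass $Z_{j+1},\dots,Z_a$. For the move (U) with index $i$, let $C_i'$ pass $C'_{i+1},\dots,C_q'$ in their current order, and then touch $K$.
\item[(v)] Merge the piles of each auxiliary band.
\end{enumerate}

At the end, the auxiliary piles stand to the right of the main band, in the order (\ref{order}). The number of bands, the least admissible $\ell$, and the length of the program are $O(w^{12}\log^2p)$. So $O(w^{24}\log^4p)$ runners and beads suffice. Increasing $\ell$ by one adds $w+2$ beads. Thus, for suitable $C$, everything fits on fewer than $p$ runners, and $\ell$ and $j$ can be chosen to give exactly $N$ beads.

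The {\it type} of a weight records the number of beads of each band on each runner. At each stage of $\Theta$, the standard motion determines a standard type. Call a type {\it reachable} if it occurs among the Weyl sections of the module obtained from $\Delta(\xi)$ at that stage.

\begin{lem}\label{unique}
At each step of $\Theta$, the only reachable type which can lead to the next standard type is the standard one.
\end{lem}

\begin{proof}
Fix a band $g$, and let $N_r$ count the beads of bands $\geq g$ on runners $\geq r$. The functor $F_r^{(b)}$ changes only $N_{r+1}$. The new value is at most $\min(N_{r+1}+b,N_r)$, with equality for the standard motion. Hence these numbers, for a reachable type, are at most the standard ones.

A type leading to the next standard type agrees with the standard type away from the two runners involved. This settles every step except the merges in a pass or a touch. In a pass, a different distribution of the beads would violate the inequality just proved. In a touch, a different distribution would put beads of each of the two bands in the pile of the other. We show that this cannot happen.

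It is clear in (i). Before $C_i$ is touched from the left, it has only touched $C_i'$ and been passed. So no bead of the band $C_i$ can lie to the left of its piles. The same reasoning applies to $Z_j$. Finally, before $C_i'$ touches $K$, the piles of $K$ have met only bands $Z_j$ and $C_l'$ with $l>i$. Such a $C_l'$ finished its passes in (ii) before $C_i'$ moved, and it touched $K$ before being passed. So it cannot have brought a bead of the band $C_i'$ to $K$.
\end{proof}

Let $G'$ be the Levi subgroup whose blocks of rows are the bands. Work over ${\mathbb Z}_p$. Let $M$ be a $G'$-lattice with a Weyl filtration whose sections all have the same type. Let $I(M)$ be the $G$-lattice obtained by the functor dual to parabolic induction. It is generated by $M$, and has a Weyl filtration with the same highest weights. Endomorphisms and contravariant forms of $I(M)$ correspond to those of $M$.

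\begin{lem}\label{form}
Let $g$ be the highest band present on runner $r$, and let $F_g$ be the functor $F_r^{(b)}$ for the corresponding factor of $G'$. Then $I(F_gM)$ is a sublattice of $F_r^{(b)}I(M)$, and the quotient is filtered by Weyl modules of other types. Given a contravariant form on $M$, the form induced on this sublattice is the natural form of $F_gM$, twisted by a central operator. Modulo $p$, this operator is a unit times $\Res(A,A')$, where $A$ is the polynomial of the moving beads and $A'$ is that of the beads of higher bands on runner $r+1$.
\end{lem}

\begin{proof}
Filter $\Lambda^bV$ by bands and use the tensor identity. The layers involving a band above $g$ contribute nothing to $F_r^{(b)}$. The first of the remaining layers is $\Lambda^bV_g$, where $V_g$ is the natural module for the factor $g$. This gives the first assertion.

The form can be computed over ${\mathbb Q}_p$. Let $v\in\Delta(\mu)$ be a highest weight vector of norm $1$. The projection of $u_i\otimes v$ to $\Delta(\mu+\epsilon_i)$ has norm $\prod_{j<i}(b_j-b_i-1)/(b_j-b_i)$; see \cite{J1}. Divide by the same expression for $G'$, and iterate $b$ times. The twist is
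$$\prod_i\prod_j\frac{b_j-b_i-1}{b_j-b_i},$$
where $i$ runs over the moving beads and $j$ over the beads of higher bands. The denominators are units. So are the numerators, unless $b_j$ lies on runner $r+1$.
\end{proof}

Let $\tau$ be the weight with the frame, the padding, $B$ and $B'$ as in $\xi$, and with the auxiliary piles in their final positions. Let $H$ be the tensor product of $R_0$ and the algebras attached by (T5) to the auxiliary bands. Let $e\in H$ be the product, over all touches, of the resultants of the two piles.

\begin{prop}\label{top}
{\rm(a)} There are maps
$$H\otimes_{R_0}\Xi\Delta(\tau)\hookrightarrow\Theta\Delta(\xi)\to\Theta\nabla(\xi)\twoheadrightarrow H\otimes_{R_0}\Xi\nabla(\tau),$$
the middle one being the natural map, whose composite has image $e(H\otimes_{R_0}\Xi L(\tau))$. The cokernel of the first map, and the kernel of the last, are filtered by Weyl modules, respectively induced modules, of nonstandard types.

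{\rm(b)} The $R_0$-module $H/eH$ has $k$ as a direct summand.
\end{prop}

\begin{proof}
Apply Lemma \ref{form} at each step of $\Theta$. This gives a sublattice $I(M)$ of $\Theta\Delta(\xi)$, where $M$ is obtained from the Weyl module for $G'$ by letting each factor perform the standard motion of its band. By Lemma \ref{unique}, the quotient has only nonstandard sections. The only twists which are not units occur at the touches. By (T5), the reduction of $I(M)$ is $H\otimes_{R_0}\Xi\Delta(\tau)$, and its contravariant dual is $H\otimes_{R_0}\Xi\nabla(\tau)$. The restricted form is then $e$ times the natural map, up to an automorphism of the source. This proves (a).

For (b), apply Lemma \ref{diagonal} twice for each $i$. The touch in (iii) identifies the polynomial of the right hand pile of $C_i$ with $U_i$. The touch in (i) then does the same for $C_i'$. The remaining factors of $e$ are those of the program. So, in the language of the Appendix, the output of the program is a model of $(H,e)$, and Theorem \ref{program} applies.
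\end{proof}

\medskip
\begin{center}{\bf Emptying the window}\end{center}
\medskip

Let $\Psi_1$ be the product of functors $F_r^{(b)}$ which moves each auxiliary pile in turn, beginning with $Z_1$, to its own padding runner. At each step, only the beads which have just arrived can move, since the padding runners are nested increasingly. A bead can enter the padding runner of a band only if its height is at least the bottom of that band. It follows, working down from the highest band, that $\Psi_1$ kills the Weyl and induced modules of nonstandard type in Proposition \ref{top}(a).

For $\tau$, the moving beads are always higher than all beads on the next runner. By (T1), $\Psi_1L(\tau)=L(\sigma)$, where $\sigma$ has each padding runner extended through its band, and has only $B$ and $B'$ in the window. Also, $\Psi_1$ commutes with $\Xi$.

Let $\lambda$ have the padding of $\sigma$ and an empty window. Let its runners $1$ and $2$ be occupied at heights $[0,\ell+w+1]$ and $[1,\ell]$, and its other frame runners at heights $[2,\ell]$. Then $\lambda$ has shape $(\ell,w+1)$.

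\begin{lem}\label{shift}
There is a product $\Psi_2$ of functors $E_r^{(b)}$ such that $\Psi_2\Xi L(\sigma)\cong X$, compatibly with dots. In particular, $R_0$ acts on $X$, and $k\otimes_{R_0}X\cong\overline X$.
\end{lem}

\begin{proof}
Consider the interval of runners from $0$ to the last one used by $\Xi$. Obtain $\sigma^+$ from $\sigma$ by placing $B'$ and $B$, in this order, on its last two runners. Let $L^0$ be the irreducible $GL_{n_0}$-module whose abacus consists of these two piles alone. Only the last two functors $E_r$ in the interval are nonzero on $L^0$. The same is true for $L(\sigma^+)$, with the same numbers in (T1). Indeed, the $w+1$ beads at the top of runner $w+1$ are cancelled by the $w+1$ beads at the bottom of runner $w$. So (T3) gives a functor $\sF$ which commutes with the $E_r$ and sends $L^0$ to $L(\sigma^+)$.

Both modules are killed by the $F_r$ within the window. By (T3) for this subinterval, $\Xi L(\sigma)=\sF(X^0)$, where $X^0$ is the corresponding $GL_{n_0}$-module.

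Next, move $B'$ to runner $w$, and then $B$ to runner $w+1$, by functors $E_r^{(b)}$. Starting from $L(\sigma^+)$, (T1) shows that the result is irreducible, with these runners occupied at heights $[1,\ell]$ and $[0,\ell+w+1]$. This module and its counterpart for $GL_{n_0}$ are killed by the $F_r$ within the frame. By (T3) for the frame, $X=\sF(X^1)$, where $X^1$ is the $GL_{n_0}$-module obtained by placing $B$ and $B'$ on runners $1$ and $2$ and applying the functors in (\ref{X}).

For $GL_{n_0}$, the frame runners start out empty. By (T5), $X^1\cong\Psi_2X^0$, where $\Psi_2$ slides each pile to the left. Now apply $\sF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Put $\Phi=\Psi_2\Psi_1\Theta$. The outer maps in Proposition \ref{top}(a) become isomorphisms under $\Psi_1$. By Donkin's conjecture, $Q(\xi)$ has socle $L(\xi)$, so it contains $\nabla(\xi)$. Thus Lemma \ref{shift} gives inclusions
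$$\Phi L(\xi)=e(H\otimes_{R_0}X)\subseteq H\otimes_{R_0}X\subseteq\Phi\nabla(\xi)\subseteq\Phi Q(\xi).$$
By Proposition \ref{split}, the composite inclusion splits after applying any $\sM_c$. Hence so does the first inclusion. The module $X$ is tilting by Lemma \ref{nested}, and $H$ is free over $R_0$, so $\sM_c(H\otimes_{R_0}X)$ is tilting. Therefore $\sM_c((H/eH)\otimes_{R_0}X)$ is tilting. By Proposition \ref{top}(b), it has $\sM_c(\overline X)$ as a direct summand.
\end{proof}

\section{Weyl modules without $p$-filtrations}

\begin{thm}\label{main}
Let $p$ be a sufficiently large prime, and let $G=SL_n$ with $n\geq p-p^{1/25}$. Then Donkin's tilting module conjecture is false for $G$, and some Weyl module for $G$ has no $\Delta^p$-filtration.
\end{thm}

\begin{proof}
Put $w=\lceil p^{1/25}\rceil+1$ and $N=p+1-w$. For large $p$, the numerical hypotheses of Theorems \ref{nontilting} and \ref{realize} hold. Together, these theorems show that Donkin's conjecture is false for $SL_N$. The conjecture passes to Levi subgroups \cite[1.5, 2.7]{D}, \cite[\S2]{BNPS2}, and $N\leq n$. So it is false for $SL_n$. The last assertion follows from Theorem \ref{JD}.
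\end{proof}

When $p\geq h$, the Weyl module can be taken to have $p$-regular highest weight, since translation from a regular weight preserves $\Delta^p$-filtrations; see \cite[\S5]{PS}.

\section{Appendix}

This section is independent of the others. Algebras are commutative, finite dimensional and graded, with $k$ in degree $0$. Polynomials in $t$ are monic and homogeneous, with $t$ of degree $1$. Let $R_0$ be generated by the coefficients of polynomials $U_1,\dots,U_q$.

A {\it program of size $m$} acts on an $R_0$-algebra $H$, an element $e\in H$, and a list of polynomials over $H$. It starts from $H=R_0$, $e=1$ and the list $(t^m)$. Its moves are as follows.
\begin{enumerate}
\item[(M)] Replace two adjacent entries by their product.
\item[(S)] Replace an entry by two factors of prescribed degrees, adjoining the universal such factorization to $H$.
\item[(Z)] Multiply $e$ by the constant term of the first entry.
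\item[(U)] Multiply $e$ by the resultant of $U_i$ and the last entry. This move is made exactly once for each $i$, in the order $q,\dots,1$.
\end{enumerate}

\begin{thm}\label{program}
Let $n=\sum\deg U_i$. Suppose that $R_0$ vanishes in degrees above $n^2$, and that $9n^2<p$. There is a program of size $O(n^4\log p)$, with $O(n^6\log^2p)$ moves, for which the $R_0$-module $H/eH$ has $k$ as a direct summand.
\end{thm}

Call $(R,e')$ a {\it model} of $(H,e)$ if there is an element $\delta\in H$ such that $R=H/\operatorname{Ann}\delta$, the ideal $\delta H$ is an $R_0$-direct summand of $H$, and $e=\pm\delta e'$. Then $R/e'R$ is a direct summand of $H/eH$. A model of a model is a model. Since (S) is a free extension, the moves can be performed in a model.

\begin{lem}\label{diagonal}
Let $P=AB$ over $R$. Let $R'$ be obtained by adjoining a universal factorization $P=A'B'$ with $\deg A'=\deg A$. Then $\Res(A,B')=\Res(A',B)$. If $\delta$ is this element and $e'\in R'$, then setting $A'=A$ makes $(R,e')$ a model of $(R',\delta e')$.
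\end{lem}

\begin{proof}
The element $\delta$ is the class of a section of a Grassmann bundle. In the generic case, specialize the roots of $A'$ to subsets of the roots of $P$. Both resultants vanish unless $A'=A$, where they agree. So they are equal, and they are killed by the coefficients of $A'-A$. The $R$-linear pushforward $R'\to R$ sends $\delta$ to $\pm1$. Hence $\delta R'=\delta R$ is a free summand of rank one. These identities persist under base change.
\end{proof}

Put $D=9n^2$. All models used below vanish in degrees above $D$. For a list $(P_1,\dots,P_r)$, the $j$th {\it cut} is the position just after $P_j$. Its {\it class} $\gamma_j$ is $P_1\cdots P_j$ divided by its leading term. Thus $\gamma_r=1$. Let $\Gamma$ be the multiplicative group generated by these classes. Its elements are polynomials in $t^{-1}$ of degree at most $D$. Since $D<p$, they satisfy $\gamma^p=1$. This is the only use of the characteristic in the Appendix.

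\begin{lem}\label{insert}
Suppose that $A=t^d\gamma_j$ is a polynomial and that $\deg P_j\geq d+D$. Then $O(m)$ moves replace the list by
$$(A,P_1,\dots,P_{j-1},P_j/A,P_{j+1},\dots,P_r),$$
without changing the model.
\end{lem}

\begin{proof}
The degree hypothesis shows that $A$ divides $P_j$. Split $P_j=A_jP_j'$, with $\deg A_j=d$. For $i=j-1,\dots,1$, merge $P_i$ with $A_{i+1}$ and split the product as $A_iP_i'$, with $\deg A_i=d$. We have $At^b=P_1\cdots P_j=A_1P_1'\cdots P_j'$ for some $b\leq m$. Make the move (Z) $b$ times. By Lemma \ref{diagonal}, this multiplies $e$ by
$$\pm\Res(A_1,t^b)=\pm\Res(A,P_1')\cdots\Res(A,P_j').$$
By the same lemma, these factors, taken from right to left, set $A_j,\dots,A_1$ equal to $A$.
\end{proof}

Call this operation an {\it insertion} at the $j$th cut. It creates a new first cut of class $\gamma_j$, multiplies the classes of the cuts preceding the $j$th by $\gamma_j$, and changes no other class. It therefore preserves $\Gamma$. The move (M) deletes a cut.

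\begin{proof}[Proof of Theorem \ref{program}]
Degrees which are not specified will be chosen at the end.

\medskip\noindent\underline{Reading the $U_i$.}
Begin with an insertion at the last cut. For $i=q,\dots,1$, insert at the next to last cut, split the last entry, and make the move (U). By Lemma \ref{diagonal}, the last entry $P$ becomes $(U_i,P/U_i)$. Merge $U_i$ with the preceding entry. The class of the deleted cut has been copied to the front, so $\Gamma$ does not shrink. At the end, $\Gamma$ contains each $t^{-\deg U_i}U_i$.

\medskip\noindent\underline{Producing a class.}
Let $\gamma=\prod\gamma_j^{a_j}\in\Gamma$, where $0\leq a_j<p$. We produce a cut of class $\gamma$ in front of all the old cuts. Insert at the last cut to obtain a working cut of class $1$. Take the indices $j$ with $a_j\neq0$ in increasing order, and suppose that the working cut has class $g$. An insertion at the old $j$th cut changes this to $g\gamma_j$, and creates a cut of class $\gamma_j$ in front of it. If $a_j=1$, go on to the next index.

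Otherwise, note that an insertion at the new cut changes an earlier class $\gamma_j^b$ to $\gamma_j^{b+1}$. Also, two insertions at a cut of class $\gamma_j^b$ produce an earlier cut of class $\gamma_j^{2b}$. So $O(\log p)$ insertions produce a cut of class $\gamma_j^{a_j-1}$ in front of the working cut. An insertion at the working cut changes this class to $g\gamma_j^{a_j}$, and its cut becomes the working cut.

The classes of the old cuts undergo a unitriangular change, so they still generate $\Gamma$. Thus the new cuts can be deleted after use. A list of length $r$ requires $O(r\log p)$ insertions.

\medskip\noindent\underline{Adjoining a root.}
Let $P$ be a polynomial of degree $d\leq D$ with $t^{-d}P\in\Gamma$. Produce this class, and insert at its cut so that $P$ becomes the first entry. Split off a first entry $t-z$. This adjoins a root $z$ of $P$ to the model, and (Z) allows us to multiply $e$ by any power of $z$. Finally, insert at the last cut, and merge the resulting power of $t$ with $t-z$. Delete all new cuts except the one following this entry. The group $\Gamma$ now also contains $1-z/t$.

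\medskip\noindent\underline{The identity.}
Adjoin all roots $y_1,\dots,y_n$ of the $U_i$, obtaining an algebra $R_1$ with maximal ideal ${\mathfrak m}=(y_1,\dots,y_n)$. For each root $y=y_i$, adjoin a root $\zeta$ of $t(t-y)$, and put $\zeta'=y-\zeta$. Then $\zeta\zeta'=0$. Adjoin two independent roots $\alpha,\alpha'$ of $t^2$. Next, adjoin a root $\beta$ of $(t-\zeta)(t+\alpha)$, and multiply $e$ by
$$\beta^2=(\zeta-\alpha)(\beta+\alpha).$$
By Lemma \ref{diagonal}, the factor $\beta+\alpha$ eliminates $\beta$ from the model, leaving the factor $\zeta-\alpha$. Obtain the factor $\zeta'-\alpha'$ in the same way. Put
$$f=(\zeta-\alpha)(\zeta'-\alpha')=\alpha\alpha'-\zeta\alpha'-\zeta'\alpha,\qquad v=\alpha f=-\zeta\alpha\alpha',$$
and let $A(t)=(t-\alpha)(t-\alpha')$. Direct calculation gives
\begin{equation}\label{three}
A(t)f=t^2f+ty\alpha\alpha',\qquad A(t)v=t^2v,\qquad A(t)\zeta f=t^2\zeta f-tyv.
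\end{equation}
Now restore the subscripts $i$. Adjoin a root $z$ of $\prod A_i(t)$, and multiply $e$ by $z^{2n}$. The final model $R$ is free over $R_1$, and $e'=z^{2n}\prod f_i$. The element $u=z^{2n-1}\prod v_i$ belongs to an $R_1$-basis of $R$.

Multiplying the relation $\prod A_i(z)=0$ by $\prod f_i$ and using (\ref{three}) shows that $e'\in{\mathfrak m}R$. Multiplying it by $\zeta_if_i\prod_{j\neq i}v_j$ shows that
$$y_iu=e'\zeta_i\prod_{j\neq i}\alpha_j.$$
So $u$ spans a trivial $R_1$-submodule of $R/e'R$, and the coefficient of $u$ modulo ${\mathfrak m}$ is a retraction onto it. Hence $k$ is a direct summand of $R/e'R$, and of $H/eH$.

\medskip\noindent\underline{Degrees.}
The models vanish in degrees above $2n^2+7n\leq D$. We adjoin $O(n)$ roots, and between these operations the list has length $O(n)$. So there are $O(n^2\log p)$ insertions. Each insertion, and each reading of a $U_i$, withdraws a factor from some entry. The factors of prescribed degree have degree at most $D$. Every entry from which a factor is withdrawn contains, through merges, the initial entry or an inserted entry of unspecified degree. Charge the withdrawal to one such constituent. If $b$ withdrawals are charged to an entry and its descendants, give it degree $(b+1)D$. Then every withdrawal leaves degree at least $D$, as required. This gives $m=O(n^4\log p)$, and Lemma \ref{insert} gives the bound on the number of moves.
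\end{proof}

\end{document}
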